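\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\K}{\Bbbk}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Fac}{\operatorname{Fac}}

\title[$S$-adic nil algebras]{An $S$-adic construction of nil algebras of Gelfand--Kirillov dimension two over any field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lenagan, Smoktunowicz and Young [Proc.\ Edinb.\ Math.\ Soc.\ 55 (2012), 461--475] built, over countable fields, a finitely generated infinite-dimensional nil algebra of Gelfand--Kirillov dimension at most 3. Using $S$-adic representations whose morphisms send letters to noncommutative polynomials, we reach the optimal value 2, and we do so over every field. This gives a negative answer to the Kurosh problem for algebras of polynomial growth over uncountable fields. We also show that every growth function of an algebra that is eventually at least $n^{2+\varepsilon}$ is equivalent to that of a nil algebra.
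\end{abstract}

\maketitle

\section{Introduction}

The size of a finitely generated algebra is measured by its \emph{growth function} $\gamma(n)$, the dimension of the space spanned by the products of at most $n$ generators. The exponent $\limsup \log\gamma(n)/\log n$ is the \emph{Gelfand--Kirillov dimension} (see~\cite{KL}). The difference $p(n)=\gamma(n)-\gamma(n-1)$ counts the words of length $n$ in a factorial language, so questions about growth are closely tied to questions about factor complexity.

An algebra is \emph{nil} when each of its elements is nilpotent. The Kurosh problem asks whether a finitely generated algebraic algebra, for instance a nil one, must be finite-dimensional. Golod~\cite{Golod} gave counterexamples over every field, but they grow exponentially. In the other direction, the theorem of Morse and Hedlund~\cite{MH} forces $p(n)\geq n+1$ in an infinite-dimensional nil algebra. Its Gelfand--Kirillov dimension is thus at least 2, and one would like to know how close to this bound a nil algebra can be.

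Over countable fields, Lenagan and Smoktunowicz~\cite{LS} found an example of Gelfand--Kirillov dimension at most 20, a bound that they lowered to 3 with Young~\cite{LSY}. The value 2 was reached for the weaker property of being Jacobson radical, again over suitable countable fields~\cite{SB1,SY}. These constructions list the elements of the algebra and treat them one after the other. Over an arbitrary field, Bell and Young~\cite{BY} obtained nil algebras whose growth is below any prescribed superpolynomial function. As far as we know, two questions remained open (see~\cite{BY,GZ}). Is there an infinite-dimensional finitely generated nil algebra of finite Gelfand--Kirillov dimension over an uncountable field? Is there one of Gelfand--Kirillov dimension 2 over some field?

More generally, one can ask which functions are growth functions of nil algebras. For arbitrary algebras the answer is due to Bell and Zelmanov~\cite{BZ}, and a conjecture of Alahmadi, Alsulami, Jain and Zelmanov (see~\cite{GZ}) predicts that being nil only excludes linear growth. Greenfeld and Zelmanov~\cite{GZ} proved an approximate version over countable fields, with a polynomial error factor and an arbitrarily slow distortion of the variable.

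For sequences, low complexity is well understood through \emph{$S$-adic representations}. Following Ferenczi~\cite{Ferenczi}, Leroy~\cite{Leroy} describes any minimal subshift with $1\leq p(n+1)-p(n)\leq 2$ by a hierarchy of blocks. Each level consists of the two or three circuits of a Rauzy graph, and a morphism tells how to assemble them into the circuits of the next level. Conditions on this sequence of morphisms then govern both the complexity and the uniform recurrence of the blocks. We borrow this way of proceeding, but we let the blocks be homogeneous polynomials instead of words.

In this paper, we answer both questions positively. Over any field and for any function $\omega$ tending to infinity, we build a two-generated nil algebra with $n+1\leq p(n)\leq n\,\omega(n)$ for large $n$, and even $p(n)\leq(1+\varepsilon)n$ for most $n$ (Theorem~\ref{thm:two}). We then prove the above conjecture, over any field, for all growth functions that are eventually at least $n^{2+\varepsilon}$ for some $\varepsilon>0$ (Theorem~\ref{thm:final}). In particular, the Gelfand--Kirillov dimensions of finitely generated nil algebras are exactly $0$ and the elements of $[2,\infty]$. We do not decide whether the growth of a nil algebra can be exactly quadratic.

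What the polynomial blocks bring is the following. All the powers of an element are computed by one finite weighted automaton, a classical observation going back to Sch\"utzenberger (see~\cite{BR}). Hence a polynomial identity of $d\times d$ matrices that recurs with bounded gaps forces the nilpotence of all elements having an automaton with $d$ states, whatever their coefficients are. Such an identity can be written in the blocks of any level, and its cost in complexity depends on $d$ but not on the level. We can therefore postpone this cost as long as we wish. Our hierarchies may be seen as dual to the chains of subspaces of~\cite{LS,LSY}, and the doubling scheme of Section~\ref{sec:growth} is adapted from one of Smoktunowicz and Bartholdi~\cite{SB2}.

Section~\ref{sec:back} fixes the notation. Section~\ref{sec:lin} gives a general criterion for being nil, together with the tools used to count factors. Section~\ref{sec:two} contains the construction of almost minimal growth. In Section~\ref{sec:growth}, we allow more blocks at each level in order to prescribe the growth.

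\section{Backgrounds}\label{sec:back}

\subsection{Words and polynomials}

Throughout, $\K$ is an arbitrary field and $\A$ is a finite ordered alphabet. The words over $\A$ form a basis of the free algebra $\K\langle\A\rangle$, the empty word being denoted by $1$. We write $\langle g,w\rangle$ for the coefficient of the word $w$ in the polynomial $g$, and we set $\langle g,h\rangle=\sum_w\langle g,w\rangle\langle h,w\rangle$.

A \emph{block} is a nonzero homogeneous polynomial $g$, and $|g|$ is its degree. Its \emph{leading word} $\widehat g$ is the lexicographically largest word having a nonzero coefficient in $g$. We have $\widehat{gh}=\widehat g\,\widehat h$, and blocks with distinct leading words are linearly independent.

A \emph{morphism} is an endomorphism of $\K\langle\A\rangle$ sending each letter to a block of positive degree. If these blocks are words, this is a substitution in the usual sense.

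\subsection{Growth and complexity}

Algebras are associative and need not have a unit. Let $A$ be an algebra generated by a finite family indexed by $\A$. We let $\gamma_A(n)$ be the dimension of the span of the images of the non-empty words of length at most $n$, and we call $p_A(n)=\gamma_A(n)-\gamma_A(n-1)$ the \emph{complexity} of $A$. Two non-decreasing functions $f$ and $g$ are \emph{equivalent} if $f(n)\leq Cg(Cn)$ and $g(n)\leq Cf(Cn)$ for some integer $C$ and all large $n$. The class of $\gamma_A$ does not depend on the generators.

Order the non-empty words by length and then lexicographically. A word is \emph{normal} if its image in $A$ is not a linear combination of images of smaller words. There are $p_A(n)$ normal words of length $n$, and the non-empty factors of a normal word are normal. The next statements are well known.

\begin{fact}\label{fact:normal}
\begin{enumerate}
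\item For $m\geq n\geq 1$, we have $p_A(m)\leq p_A(n)^{\lceil m/n\rceil}$.
\item If $A$ is nil and infinite-dimensional, then $p_A(n)\geq n+1$ for all $n\geq 1$.
\end{enumerate}
\end{fact}

\begin{proof}
A word of length $m$ is covered by $\lceil m/n\rceil$ factors of length $n$ at fixed positions, which gives (1). For (2), K\"onig's lemma provides an infinite word all of whose factors are normal. It is not ultimately periodic, since large powers of any word vanish in $A$. Such a word has at least $n+1$ factors of length $n$~\cite{MH}.
\end{proof}

We say that $A$ is \emph{absolutely nil} if $M_r(R)\otimes_\K A$ is nil for every $r\geq 1$ and every commutative unital $\K$-algebra $R$. In that case $A$, its matrix algebras, its polynomial algebras and its scalar extensions are all nil.

\subsection{Linear languages}

For words $a,b$ and a polynomial $g$, put
\[
a^{-1}gb^{-1}=\sum_w\langle g,awb\rangle\,w.
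\]
A \emph{linear language} is a graded subspace $D=\bigoplus_n D_n$ of $\K\langle\A\rangle$ that is stable under all these operations.

\begin{definition}
Let $g$ be a block and let $0\leq i\leq j\leq|g|$. The \emph{window} $g[i,j]$, of \emph{length} $j-i$, is the span of the polynomials $a^{-1}gb^{-1}$ with $|a|=i$ and $|b|=|g|-j$. For a set $G$ of blocks, $\Fac_n(G)$ is the sum of all windows of length $n$ of elements of $G$.
\end{definition}

The space $\Fac(G)=\bigoplus_n\Fac_n(G)$ is a linear language. If $G$ is a set of words, it is spanned by their usual factors.

Given a linear language $D$, let $I(D)$ be the set of polynomials $f$ without constant term such that $\langle f,h\rangle=0$ for all $h\in D$. Since $\langle afb,h\rangle=\langle f,a^{-1}hb^{-1}\rangle$, this is a graded two-sided ideal. We let $A(D)$ be the quotient by $I(D)$ of the algebra of polynomials without constant term. It is graded and generated by the letters, and by duality in each degree,
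\begin{equation}\label{eq:dual}
p_{A(D)}(n)=\dim D_n\qquad(n\geq 1).
\end{equation}

\subsection{Identities of matrices}

A polynomial is an \emph{identity of order $d$} if it is killed by every unital homomorphism $\K\langle\A\rangle\to M_d(R)$, for every commutative unital $\K$-algebra $R$. The identities of order $d$ form a two-sided ideal. We will use the classical identity of algebraicity
\[
\Phi_d(u,v)=\sum_{\pi}\operatorname{sgn}(\pi)\,u^{\pi(0)}v\,u^{\pi(1)}v\cdots u^{\pi(d)}v,
\]
where $\pi$ runs over the permutations of $\{0,\dots,d\}$. This expression is multilinear and alternating in $1,u,\dots,u^d$. By the Cayley--Hamilton theorem, $\Phi_d(u,v)$ is thus an identity of order $d$ for all polynomials $u$ and $v$. Each of its terms is a product of $\delta_d$ factors $u$ or $v$, and we set
\[
\delta_d=\frac{(d+1)(d+2)}{2},\qquad c_d=\big((d+1)!\big)^2\,\delta_d.
\]

\section{Nil algebras using linear languages}\label{sec:lin}

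Our first goal is the following criterion.

\begin{theorem}\label{thm:nil}
Let $G$ be a set of blocks. Assume that for every $d\geq 1$ there is a finite set $H_d$ of blocks that are identities of order $d$, such that all but finitely many elements of $G$ are linear combinations of products of elements of $H_d$. Then $A(\Fac(G))$ is absolutely nil.
\end{theorem}

\subsection{Windows of a product}

Let $g$ and $h$ be blocks and let $m=|g|$. For $|w|=m$ we have $\langle gh,ww'\rangle=\langle g,w\rangle\langle h,w'\rangle$. As $g$ and $h$ are nonzero, it follows that
\begin{equation}\label{eq:product}
(gh)[i,j]=\begin{cases}
g[i,j]&\text{if } j\leq m,\\
g[i,m]\,h[0,j-m]&\text{if } i\leq m\leq j,\\
h[i-m,j-m]&\text{if } m\leq i,
\end{cases}
\end{equation}
where the product of two subspaces is the span of the products of their elements. Thus, exactly as for words, a window of a product of blocks only depends on the factors that it meets and on its position relative to them. Moreover, a window that covers a whole factor is contained in the ideal generated by this factor.

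We will also use an obvious remark: if a block $g$ is a linear combination of blocks $g_1,\dots,g_s$ of the same degree, then $g[i,j]\subset\sum_t g_t[i,j]$.

\subsection{Proof of Theorem~\ref{thm:nil}}

Let $D=\Fac(G)$ and fix $d$. In a product of elements of $H_d$, any window of length at least $2\max_{h\in H_d}|h|$ covers a whole factor, so it consists of identities of order $d$. The finitely many exceptional elements of $G$ have bounded degree. Hence there is an integer $n_d$ such that
\begin{equation}\label{eq:ident}
\text{every element of $D_n$ with $n\geq n_d$ is an identity of order $d$.}
\end{equation}

Take an element of $M_r(R)\otimes A(D)$ and lift it to $f=\sum_{1\leq|w|\leq m}f_w\otimes w$, with $f_w\in M_r(R)$. We extend the pairing by linearity, so that $\langle f^j,h\rangle\in M_r(R)$ for $h\in\K\langle\A\rangle$. Let $P$ be the set of words of length less than $m$ and let $t$ be a commuting variable. For each letter $a$, define a $P\times P$ matrix $\mu(a)$ with entries in $M_r(R[t])$ by
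\[
\mu(a)_{z,za}=\mathrm{Id}\quad\text{if } za\in P,\qquad\qquad \mu(a)_{z,1}=t\,f_{za},
\]
the other entries being zero. This defines a homomorphism $\mu:\K\langle\A\rangle\to M_d(R[t])$, where $d=r\,\mathrm{Card}(P)$.

In this automaton, the paths from the state $1$ to itself that are labelled by $w$ correspond to the factorizations $w=w_1\cdots w_j$ with $1\leq|w_i|\leq m$. The weight of such a path is $t^jf_{w_1}\cdots f_{w_j}$. Therefore, for every polynomial $h$,
\[
\mu(h)_{1,1}=\sum_{j\geq 0}t^j\langle f^j,h\rangle.
\]

Let $j\geq\max(n_d,1)$ and $h\in D_n$. If $n\geq n_d$, then $\mu(h)=0$ by~\eqref{eq:ident}, so $\langle f^j,h\rangle=0$. If $n<n_d$, then $\langle f^j,h\rangle=0$ too, because $f^j$ has no term of degree less than $j$. Expanding in a $\K$-basis of $M_r(R)$, we get $f^j\in M_r(R)\otimes I(D)$. \qed

\subsection{Weight of a block}

A window of a word is a line, whereas a window of a block may have a large dimension. We control it by the ranks of the coefficient matrices, in the manner of Nisan~\cite{Nisan}.

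\begin{definition}
Let $g$ be a block. For $0\leq i\leq|g|$, let $r_g(i)$ be the rank of the matrix $(\langle g,ab\rangle)_{|a|=i,\,|b|=|g|-i}$. The \emph{weight} of $g$ is
\[
Q(g)=\sum_{i=1}^{|g|}r_g(i)^2.
\]
\end{definition}

Observe that $r_g(i)=\dim g[0,i]=\dim g[i,|g|]$ and that $r_g(0)=r_g(|g|)=1$. We have $Q(g)\geq|g|$, with equality when $g$ is a word.

\begin{lemma}\label{lem:weight}
Let $g$ and $h$ be blocks.
\begin{enumerate}
\item We have $r_{gh}(i)=r_g(i)$ for $i\leq|g|$ and $r_{gh}(|g|+i)=r_h(i)$ for $i\leq|h|$. Hence $Q(gh)=Q(g)+Q(h)$.
\item If $g$ is a linear combination of blocks $g_1,\dots,g_s$ of degree $|g|$, then $Q(g)\leq s\sum_tQ(g_t)$.
\item We have $\dim g[i,j]\leq\frac12\big(r_g(i)^2+r_g(j)^2\big)$. Hence $\dim\Fac_n(g)\leq Q(g)$ for all $n\geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from~\eqref{eq:product}, and the second from $r_g(i)\leq\sum_t r_{g_t}(i)$ and the Cauchy--Schwarz inequality.

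For the third, choose words $a_s$ such that the $a_s^{-1}g$ form a basis of $g[i,|g|]$, and words $b_t$ such that the $gb_t^{-1}$ form a basis of $g[0,j]$. Left and right quotients commute, so the $a_s^{-1}gb_t^{-1}$ span $g[i,j]$. This gives $\dim g[i,j]\leq r_g(i)r_g(j)$. It remains to sum over all windows of length $n$.
\end{proof}

The point of the next lemma is that the constant $c_d$ does not depend on the blocks.

\begin{lemma}\label{lem:phi}
Let $u$ and $v$ be linearly independent blocks of the same degree, and let $h=\Phi_d(u,v)$. Then $h$ is a block of degree $\delta_d|u|$, the blocks $hu$ and $uh$ are linearly independent, and
\[
Q(h)\leq c_d\max\{Q(u),Q(v)\}.
\]
\end{lemma}

\begin{proof}
The homogeneous component of degree $m|u|$ of $\K\langle\A\rangle$ is the $m$-th tensor power of the component of degree $|u|$. Hence the $2^m$ products of $m$ factors $u$ or $v$ are linearly independent. The $(d+1)!$ products occurring in $h$ are distinct, so $h\neq 0$. The products occurring in $hu$ end with $u$ and those occurring in $uh$ end with $v$, so $hu$ and $uh$ are independent. The inequality follows from the first two items of Lemma~\ref{lem:weight}.
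\end{proof}

\section{An $S$-adic nil algebra satisfying $n+1\leq p(n)\leq n\,\omega(n)$}\label{sec:two}

We now take $\A=\{x,y\}$ and show that the lower bound of Fact~\ref{fact:normal} is nearly attained.

\begin{theorem}\label{thm:two}
Let $\K$ be a field, let $\varepsilon>0$ and let $\omega:\N\to\mathbb{R}$ tend to infinity. There is an infinite-dimensional, absolutely nil, graded $\K$-algebra $A$, generated by two elements of degree one, such that
\begin{enumerate}
\item $n+1\leq p_A(n)\leq n\,\omega(n)$ for all large $n$;
\item $p_A(n)\leq(1+\varepsilon)n$ for all $n$ in a set of logarithmic density one;
\item $\liminf\gamma_A(n)/n^2\leq(1+\varepsilon)/2$.
\end{enumerate}
\end{theorem}

With $\omega(n)=\log n$, we obtain an algebra of Gelfand--Kirillov dimension exactly 2.

\subsection{Definition of the morphisms}

Let $(N_k)_{k\geq 1}$ be positive integers, to be chosen in Section~\ref{sub:choice}, such that
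\[
q=\prod_{k\geq 1}\left(1+\frac{c_k}{N_k}\right)<\infty.
\]
Our directive word is the sequence of morphisms
\[
\tau_k:\begin{cases}x\mapsto x^{N_k}\,\Phi_k(x,y)\,x\\ y\mapsto x^{N_k+1}\,\Phi_k(x,y).\end{cases}
\]
The blocks of level $k$ are $u_k=\tau_1\cdots\tau_{k-1}(x)$ and $v_k=\tau_1\cdots\tau_{k-1}(y)$. In other words, $u_1=x$, $v_1=y$ and, with $h_k=\Phi_k(u_k,v_k)$,
\begin{equation}\label{eq:rec}
u_{k+1}=u_k^{N_k}h_ku_k,\qquad v_{k+1}=u_k^{N_k+1}h_k.
\end{equation}
By Lemma~\ref{lem:phi} and induction, $u_k$ and $v_k$ are linearly independent blocks of the same degree $L_k$, where $L_1=1$ and $L_{k+1}=(N_k+\delta_k+1)L_k$. We put
\[
D=\Fac(\{u_k\mid k\geq 1\}),\qquad A=A(D).
\]

\begin{example}
We have $\Phi_1(x,y)=yxy-xyy$, so $u_2=x^{N_1}(yxy-xyy)x$ and $v_2=x^{N_1+1}(yxy-xyy)$. Every element of $D$ of large degree therefore vanishes when $x$ and $y$ are replaced by scalars $\alpha$ and $\beta$. This says precisely that $\alpha x+\beta y$ is nilpotent in $A$, for all $\alpha$ and $\beta$ at once.
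\end{example}

\begin{lemma}\label{lem:Anil}
The algebra $A$ is infinite-dimensional and absolutely nil.
\end{lemma}

\begin{proof}
The space $D$ contains blocks of arbitrarily large degree, so $A$ is infinite-dimensional by~\eqref{eq:dual}. The blocks $u_{d+1}$ and $v_{d+1}$ are multiples of $h_d$, hence identities of order $d$, and every $u_k$ with $k>d$ is a linear combination of products of them. So Theorem~\ref{thm:nil} applies with $H_d=\{u_{d+1},v_{d+1}\}$.
\end{proof}

\subsection{Computation of the complexity}

\begin{lemma}\label{lem:Qk}
For all $k$, we have $Q(u_k)=Q(v_k)\leq qL_k$ and $Q(h_k)\leq c_kqL_k$.
\end{lemma}

\begin{proof}
The equality follows from~\eqref{eq:rec} and the additivity of $Q$. Lemma~\ref{lem:phi} then gives $Q(h_k)\leq c_kQ(u_k)$, so $Q(u_{k+1})\leq(N_k+1+c_k)Q(u_k)$. Hence the ratio $Q(u_k)/L_k$, which equals $1$ for $k=1$, is multiplied by at most $1+c_k/N_k$ from level $k$ to level $k+1$.
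\end{proof}

The next proof splits the windows into two families. They play the role of the two circuits of a Sturmian Rauzy graph: a short one that reads $u_k$, and a long one that goes once through $h_k$.

\begin{proposition}\label{prop:count}
For all $k\geq 1$ and $1\leq n\leq N_kL_k$, we have $p_A(n)\leq q\big(n+(c_k+2)L_k\big)$.
\end{proposition}

\begin{proof}
We drop the index $k$ from $u_k$, $h_k$, $N_k$ and $L_k$. For $j\leq k$, the block $u_j$ is a left factor of $u_{k+1}$. For $j>k$, it is a linear combination of products of $u_{k+1}$ and $v_{k+1}$. So $D_n$ is contained in the sum of the windows of length $n$ of such products.

By~\eqref{eq:rec}, any of these is a product of copies of $u$ and $h$ in which two copies of $h$ are separated by at least $N$ copies of $u$. A window of length $n\leq NL$ meets at most one copy of $h$. By~\eqref{eq:product}, it is a window of
\[
g=u^{N+1}hu^{N+1}.
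\]
In $g$, the factor $h$ lies between the positions $a=(N+1)L$ and $b=a+|h|$. By Lemma~\ref{lem:weight}, the function $r_g$ is $L$-periodic on $[0,a]$ and on $[b,|g|]$, and the sum of $r_g^2$ over a period is $Q(u)$.

The windows that do not meet $h$ are among the $g[i,i+n]$ with $0\leq i<L$. By Lemma~\ref{lem:weight}(3), their dimensions add up to at most $Q(u)$.

The windows that meet $h$ are the $g[i,i+n]$ with $a-n<i<b$. Their left ends are distinct points of $(a-n,b)$ and their right ends are distinct points of $(a,b+n)$. Over each of these two intervals, the sum of $r_g^2$ is at most $\lceil n/L\rceil Q(u)+Q(h)$. By Lemma~\ref{lem:weight}(3), this also bounds the sum of the dimensions of these windows.

Thus $\dim D_n\leq(n/L+2)Q(u)+Q(h)$, and we conclude with Lemma~\ref{lem:Qk} and~\eqref{eq:dual}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}\label{sub:choice}

We may assume that $\varepsilon\leq 1$. Put $t_k=3(c_k+2)/\varepsilon$. The numbers $c_k$ and $t_k$ do not depend on the $N_j$, so we can take the $N_k$ large enough to have $q\leq 1+\varepsilon/3$ and, for all $k$,
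\[
N_k\geq c_k,\qquad N_k\geq(2t_{k+1})^{(k+1)^2},\qquad\omega(n)\geq 4c_{k+1}+10\quad\text{for all } n\geq N_k.
\]
Write $M_k=N_kL_k$. As $c_k\geq\delta_k+1$, we have $L_{k+1}\leq 2M_k$.

The lower bound in (1) comes from Lemma~\ref{lem:Anil} and Fact~\ref{fact:normal}. Let $k\geq 2$ and $M_{k-1}<n\leq M_k$. Then $L_k\leq 2n$ and $n\geq N_{k-1}$, so Proposition~\ref{prop:count} gives
\[
p_A(n)\leq(4c_k+10)\,n\leq n\,\omega(n).
\]
This proves (1).

If moreover $n\geq t_kL_k$, the same proposition gives $p_A(n)\leq(1+\varepsilon/3)^2n\leq(1+\varepsilon)n$. So the integers $n>M_1$ for which this last inequality fails lie in the intervals $(M_{k-1},2t_kM_{k-1})$, $k\geq 2$. For $M_{k-1}<X\leq M_k$, the sum of their inverses up to $X$ is at most $k\log(2t_k)$, while $\log X\geq\log N_{k-1}\geq k^2\log(2t_k)$. This proves (2).

Finally, summing the bound of Proposition~\ref{prop:count} over $n\leq M_k$, we get
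\[
\frac{\gamma_A(M_k)}{M_k^2}\leq q\left(\frac12+\frac1{2M_k}+\frac{c_k+2}{N_k}\right).
\]
The right-hand side tends to $q/2$, which proves (3). \qed

\begin{corollary}
Over any field, there is a two-generated infinite-dimensional Lie algebra of Gelfand--Kirillov dimension at most 2 in which every element is ad-nilpotent.
\end{corollary}

\begin{proof}
Take the Lie subalgebra of $A$ generated by $x$ and $y$, with $\omega(n)=\log n$. Its growth is bounded by that of $A$, and $a^m=0$ implies $(\operatorname{ad}a)^{2m-1}=0$. If it had a finite basis, the ordered monomials in this basis would span $A$. Only finitely many of them are nonzero, so $A$ would be finite-dimensional.
\end{proof}

\section{Realization of growth functions}\label{sec:growth}

Two blocks per level were enough to keep the growth low. To prescribe it, we now use levels of degree about $2^j$ with a prescribed number $K_j$ of blocks. This will lead to Theorem~\ref{thm:final}, through the following intermediate result.

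\begin{proposition}\label{prop:real}
Let $(e_j)_{j\geq 0}$ be a sequence of positive integers that tends to infinity and satisfies $e_{j+1}\leq 2e_j$. Put $K_j=2^{e_j}$ and $S(m)=\sum_{j\leq m}4^jK_j$. Over any field, there is a finitely generated, absolutely nil, graded algebra $A$ such that, for all large $m$,
\[
\gamma_A(2^m)\leq 195\,S(m+1)\qquad\text{and}\qquad\gamma_A(2^{m+4})\geq\frac{S(m)-S(1)}{16}.
\]
\end{proposition}

The sequence $(e_j)$ is not assumed to be monotone.

\subsection{Definition of the levels}

Choose integers $1\leq i_1<i_2<\cdots$ such that
\begin{equation}\label{eq:ik}
K_m\geq c_k\quad\text{for all } m\geq i_k,\qquad\text{and}\qquad 2^{i_{k+1}-i_k}\geq 3\cdot 2^kc_k.
\end{equation}
We define by induction a set $W_j$ of $K_j$ blocks, with a common degree $\ell_j$ and distinct leading words. The set $W_0$ is an alphabet with $K_0$ letters. Suppose that $W_0,\dots,W_j$ are defined.

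\begin{enumerate}
\item Choose $C_j\subset W_j$ with $\max\{1,K_{j+1}/K_j\}$ elements. This is possible since $K_{j+1}\leq K_j^2$. For $j\geq 1$, we ask that $C_j$ contain the block $z_j$ given by Lemma~\ref{lem:marker} below.
\item If $j=i_{k+1}-1$ for some $k\geq 1$, choose distinct blocks $u,v\in W_{i_k}$ and define the \emph{spacer}
\[
s_j=u^{c_k}\,\Phi_k(u,v)\,u^{c_k}.
\]
For all other $j$, put $s_j=1$.
\item The blocks $ws_jc$ with $w\in W_j$ and $c\in C_j$ have distinct leading words, and there are $\max\{K_j,K_{j+1}\}$ of them. Let $W_{j+1}$ consist of any $K_{j+1}$ of these blocks.
\end{enumerate}

\begin{lemma}\label{lem:marker}
For $j\geq 1$, there is a block $z_j\in W_j$ whose leading word has no period less than or equal to $\ell_{j-1}/2$.
\end{lemma}

\begin{proof}
Either $C_{j-1}$ is a singleton or $W_j=W_{j-1}s_{j-1}C_{j-1}$. In both cases, $W_j$ contains two distinct blocks $ws_{j-1}c$ and $w's_{j-1}c$. Let $\xi$ and $\eta$ be their leading words and let $t\leq\ell_{j-1}$ be the last position at which they differ. If $\xi$ and $\eta$ had periods $a$ and $b$ not exceeding $\ell_{j-1}/2$, then $t+a+b\leq\ell_j$ and
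\[
\xi_t=\xi_{t+a}=\eta_{t+a}=\eta_{t+a+b}=\xi_{t+a+b}=\xi_{t+b}=\eta_{t+b}=\eta_t,
\]
a contradiction.
\end{proof}

We set
\[
G_j=\{z_jwz_jz_j\mid w\in W_j\},\qquad D=\Fac\Big(\bigcup_{j\geq 2}G_j\Big),\qquad A=A(D).
\]
Every element of $W_{i_{d+1}}$ is a multiple of some $\Phi_d(u,v)$, hence an identity of order $d$. For $j\geq i_{d+1}$, the elements of $W_j$, and so those of $G_j$, are linear combinations of products of elements of $W_{i_{d+1}}$. By Theorem~\ref{thm:nil}, the algebra $A$ is absolutely nil.

\begin{lemma}\label{lem:Qj}
Let $Q_j=\max_{w\in W_j}Q(w)$. Then $2^j\leq\ell_j\leq Q_j\leq 3\cdot 2^j$ for all $j$, and $Q(s_{i_{k+1}-1})\leq 9c_k2^{i_k}$ for all $k$.
\end{lemma}

\begin{proof}
We have $\ell_{j+1}\geq 2\ell_j$ and $Q_{j+1}\leq 2Q_j+Q(s_j)$, where $Q(1)=0$. Lemma~\ref{lem:phi} gives $Q(s_{i_{k+1}-1})\leq 3c_kQ_{i_k}$. With~\eqref{eq:ik}, we obtain
\[
Q_{i_{k+1}}\leq\big(2^{i_{k+1}-i_k}+3c_k\big)Q_{i_k}\leq 2^{i_{k+1}-i_k}(1+2^{-k})\,Q_{i_k}.
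\]
At all other levels $Q_j/2^j$ does not increase. Since $Q_0=1$ and $\prod_{k\geq 1}(1+2^{-k})<3$, both claims follow.
\end{proof}

\subsection{Upper bound}

\begin{lemma}\label{lem:upper}
For $m\geq i_1$ and $1\leq n\leq 2^m$, we have
\[
\dim\Fac_n\Big(\bigcup_{j>m}G_j\Big)\leq 51\cdot 2^m\max\{K_m,K_{m+1}\}.
\]
\end{lemma}

\begin{proof}
Let $k$ be such that $i_k\leq m<i_{k+1}$. Write $i=i_k$ and $s=s_{i_{k+1}-1}=u^{c_k}\Phi_k(u,v)u^{c_k}$. Call \emph{chain} any product
\[
w_1t_1w_2t_2\cdots t_{2r-1}w_{2r}\qquad(r\geq 1)
\]
in which $t_a\in\{1,s\}$ and $w_a\in W_m$ for all $a$, and $w_a\in C_m$ for even $a$. The elements of $W_{m+1}$ are chains, and two chains joined by $1$ or by $s$ form a chain. Hence the elements of $W_j$ are chains for $m<j\leq i_{k+1}$, and linear combinations of chains for $j>i_{k+1}$. It is thus enough to consider the windows of chains.

Let $P=(W_m\times C_m)\cup(C_m\times W_m)$, a set with at most $2\max\{K_m,K_{m+1}\}$ elements. As $n\leq\ell_m$, a window of length $n$ of a chain cannot extend on both sides of a factor $w_a$. So it is a window of $ww'$ or of $wsw'$ for some $(w,w')\in P$. We bound the dimensions using Lemma~\ref{lem:weight}(3) and Lemma~\ref{lem:Qj}.

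For each pair, $Q(ww')\leq 6\cdot 2^m$. For $wsw'$ there are two cases.
\begin{itemize}
\item If $n>c_k2^i$, then $Q(s)\leq 9n$, so $Q(wsw')\leq 15\cdot 2^m$.
\item If $n\leq c_k2^i$, then $n\leq|u^{c_k}|$, so a window that meets $w$ or $w'$ does not reach the factor $\Phi_k(u,v)$. Hence any window of length $n$ of $wsw'$ is a window of $wu^{2^{m-i}}$, of $u^{2^{m-i}}w'$ or of $s$. The first two blocks have weight at most $6\cdot 2^m$ each. The third does not depend on the pair, and $Q(s)\leq 9c_k2^i\leq 9K_m2^m$ by~\eqref{eq:ik}.
\end{itemize}
In both cases the total dimension is at most $21\cdot 2^m\,\mathrm{Card}(P)+9K_m2^m$, and the lemma follows.
\end{proof}

An element of $G_j$ has degree and weight at most $12\cdot 2^j$. By Lemma~\ref{lem:weight}(3), its windows of positive length span a space of dimension at most $144\cdot 4^j$. Adding the contributions of the levels $j\leq m$ and $j>m$, we get for $m\geq i_1$
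\[
\gamma_A(2^m)\leq 144\,S(m)+51\cdot 4^m\max\{K_m,K_{m+1}\}\leq 195\,S(m+1).
\]

\subsection{Lower bound}

If $g$ is a block and $\widehat g=a\xi b$, then $\xi$ is the leading word of $a^{-1}gb^{-1}$. So $\dim D_n$ is at least the number of factors of length $n$ of the leading words of the elements of $G_j$.

Fix $j\geq 2$, put $r=2^{j-2}\leq\ell_{j-1}/2$, and let $2\ell_j+r<n\leq 2\ell_j+2r$. For $w\in W_j$ and $0\leq t<r$, consider the factor of length $n$ of $\widehat z_j\,\widehat w\,\widehat z_j\,\widehat z_j$ that starts $t$ letters before the displayed occurrence of $\widehat w$. It consists of $t$ letters, then $\widehat w\,\widehat z_j$, then some more letters.

These $rK_j$ words are distinct. Indeed, if $(w,t)$ and $(w',t')$ give the same word with $t\neq t'$, then $\widehat z_j$ occurs in it at two positions that differ by $|t-t'|<r$. Thus $\widehat z_j$ has period $|t-t'|$, against Lemma~\ref{lem:marker}. If $t=t'$, then $\widehat w=\widehat{w'}$, so $w=w'$.

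Hence $p_A(n)\geq rK_j$ for $r$ values of $n$. These values lie in $(2\ell_j,3\ell_j]$. The intervals $(2\ell_j,3\ell_j]$ are pairwise disjoint, and $3\ell_m\leq 2^{m+4}$ by Lemma~\ref{lem:Qj}. Therefore
\[
\gamma_A(2^{m+4})\geq\sum_{j=2}^m4^{j-2}K_j=\frac{S(m)-S(1)}{16},
\]
and Proposition~\ref{prop:real} is proved. \qed

\subsection{Final result}

It remains to recognize the functions that Proposition~\ref{prop:real} produces.

\begin{theorem}\label{thm:final}
Let $g$ be a function of one of the following two kinds:
\begin{enumerate}
\item $g(n)=n^2f(n)$, where $f\geq 1$ is non-decreasing and unbounded and satisfies $f(2n)\leq f(n)^2$ for all $n\geq 1$;
\item $g$ is the growth function of a finitely generated algebra, and $g(n)\geq n^{2+\varepsilon}$ for some $\varepsilon>0$ and all large $n$.
\end{enumerate}
Then, over any field, there is a finitely generated, absolutely nil, graded algebra whose growth function is equivalent to $g$.
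\end{theorem}

\begin{proof}
In the first case, $f(1)>1$ since $f$ is unbounded. The integers $e_j=\lceil\log_2f(2^j)\rceil$ satisfy the hypotheses of Proposition~\ref{prop:real}, and $g(2^m)\leq S(m)\leq 3g(2^m)$. The result follows.

In the second case, we may assume that $\varepsilon\leq 1$. Let $p(n)=g(n)-g(n-1)$ and $\Delta_j=g(2^{j+1})-g(2^j)$, and put
\[
b_j=\left\lceil\log_2\max\big\{\Delta_j,\,2^{(2+\varepsilon)j+1}\big\}\right\rceil,\qquad a_j=b_j-2j\geq\varepsilon j+1.
\]
By the hypothesis on $g$, there is a constant $C$ such that for all $m$,
\begin{equation}\label{eq:sum}
g(2^{m+1})-g(1)\leq\sum_{j\leq m}2^{b_j}\leq C\,g(2^{m+1}).
\end{equation}

Let $i<j$. We have $p(2^{i+1})\leq\Delta_i\leq 2^{b_i}$, so Fact~\ref{fact:normal}(1) gives $\log_2p(n)\leq 2^{j-i}b_i$ for $2^j<n\leq 2^{j+1}$. Hence $\log_2\Delta_j\leq j+2^{j-i}b_i$ and
\[
a_j\leq\max\{2^{j-i}b_i,\ j+1\}=2^{j-i}b_i,
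\]
the equality being due to $b_i\geq i+1$. Moreover, $b_i=a_i+2i\leq(1+2/\varepsilon)a_i$. If $c$ is an integer with $2^c\geq 1+2/\varepsilon$, we thus have
\begin{equation}\label{eq:almost}
a_j\leq 2^{j-i+c}a_i\qquad\text{for all } i\leq j.
\end{equation}

Now define
\[
e_j=\max_{t\geq j}\,\lceil 2^{j-t}a_t\rceil.
\]
By~\eqref{eq:almost}, we have $2^{j-t}a_t\leq a_{j+c}$ for $t\geq j+c$. So the maximum exists and
\[
a_j\leq e_j\leq\max\{a_j,\dots,a_{j+c}\}.
\]
In particular $e_j$ tends to infinity. We also have $e_{j+1}\leq 2e_j$, because $\lceil 2\theta\rceil\leq 2\lceil\theta\rceil$ for every real $\theta$. Proposition~\ref{prop:real} therefore applies. Since $2^{b_j}\leq 4^jK_j\leq\sum_{t=j}^{j+c}2^{b_t}$, the inequalities~\eqref{eq:sum} give
\[
g(2^{m+1})-g(1)\leq S(m)\leq(c+1)\,C\,g(2^{m+c+1}),
\]
so the growth function of the resulting algebra is equivalent to $g$.
\end{proof}

\begin{corollary}
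Over any field, the set of Gelfand--Kirillov dimensions of finitely generated nil algebras is $\{0\}\cup[2,\infty]$. Moreover, for every real $\alpha>2$, some nil algebra has growth equivalent to $n^\alpha$.
\end{corollary}

\begin{proof}
Fact~\ref{fact:normal}(2) excludes the values in $(0,2)$. Finite-dimensional algebras give $0$ and Theorem~\ref{thm:two} gives $2$. For the other values, apply Theorem~\ref{thm:final} with $f(n)=(2n)^{\alpha-2}$ or $f(n)=2^n$.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:two} the function $\omega$ may tend to infinity as slowly as we like, but our proof does not allow it to be bounded. The reason is the term $c_kL_k$ in Proposition~\ref{prop:count}, which dominates when $n$ is close to $L_k$. We do not know whether an infinite-dimensional nil algebra can satisfy $\gamma(n)=O(n^2)$. Likewise, Theorem~\ref{thm:final} leaves open the growth functions with $\liminf\log g(n)/\log n=2$ that are not equivalent to a function of the first kind.
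\end{remark}

\end{document}
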